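\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\SB}{\mathcal B}
\newcommand{\SC}{\mathcal C}
\newcommand{\SE}{\mathcal E}
\newcommand{\SF}{\mathcal F}
\newcommand{\SL}{\mathcal L}
\newcommand{\SO}{\mathcal O}
\newcommand{\Sch}{\mathcal S}
\newcommand{\SW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\WF}{WF}

\begin{document}
\title{Finitely many point sources determine a Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
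\maketitle

\begin{abstract}
We study the formally determined inverse problem of recovering a metric and a potential from the waves of finitely many point sources, recorded on an open set. We show that every closed Riemannian manifold of dimension at least two, together with a potential on it, is determined by the waves of any sufficiently dense finite set of sources. The recording set is arbitrary, and the positions, times and strengths of the sources need not be known. For a simple metric on a ball, finitely many sources outside the ball suffice. No smallness, analyticity or convex foliation is assumed, and the competing medium is arbitrary. The proof combines unique continuation and Gaussian beams, tools also used in \cite{AFO1,AFO2,GO}.
\end{abstract}

\section{Introduction}

An inverse problem for the wave equation is usually posed with infinitely many experiments as data. Here we solve one with finitely many, each consisting of a single impulse at a single point of a medium at rest.

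By a \emph{medium} we mean a triple $(M,g,q)$, where $(M,g)$ is a smooth, complete, connected Riemannian manifold without boundary, of dimension $n\ge2$, and $q\in C^\infty(M)$ is real and bounded. A \emph{source} consists of a position $p_j\in M$, a time $t_j\in\RR$ and a strength $\alpha_j\in\RR\setminus\{0\}$. Given sources indexed by $j=1,\dots,J$, we let $u_j$ be the solution to
\begin{equation}\label{eq:wave}
(\pa_t^2-\Delta_g+q)u_j=\alpha_j\,\delta_{t_j}\otimes\delta_{p_j},\qquad u_j=0\ \text{ for } t<t_j .
\end{equation}
The data are the restrictions $u_j|_{\RR\times\SO}$, where $\SO\subset M$ is a nonempty open set in which the medium is known. By unique continuation, each of these is determined by its Cauchy data on a hypersurface of $\SO$. The data and the unknowns therefore both consist of finitely many functions of $n$ variables, and the problem is formally determined. Isometries fixing $\SO$ are the natural obstruction to uniqueness.

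Our hypotheses concern the directions from which the waves first arrive. The arrival time of $u_j$ is
\[
\psi_j(x)=t_j+d_g(x,p_j).
\]
We call the $j$th source \emph{regular} at $x$ if $x\neq p_j$ and $x$ is not in the cut locus of $p_j$. Then $\psi_j$ is smooth near $x$. We set
\[
\SE(x)=\{\nabla\psi_j(x): \text{the $j$th source is regular at } x\},
\]
which is a finite set of unit vectors in $T_xM$. We say that $x$ is \emph{surrounded} if, for every open hemisphere $H$ of the unit sphere in $T_xM$, no nonzero homogeneous polynomial of degree four vanishes on $\SE(x)\cap H$. This holds as soon as $\SE(x)$ is $\ep_n$-dense in the sphere, for some $\ep_n>0$ depending only on $n$ (Lemma \ref{lem:directions}).

We assume that there is a connected open set $\SW\subset M$ with the following properties.
\begin{enumerate}
\item[(H1)] Every point of $\SW$ is surrounded.
\item[(H2)] Either $\SW=M$, or else $\SW$ is simply connected, $\SW\cup\SO=M$, and $\SW\cap\SO$ is nonempty and connected.
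\end{enumerate}
Hypothesis (H1) allows us to extend the known region across any of its boundary points. Hypothesis (H2) serves only to glue these local extensions.

\begin{thm}\label{thm:main}
Let $(M,g,q)$ be a medium with $J$ sources satisfying \textup{(H1)} and \textup{(H2)}. Let $(\tilde M,\tilde g,\tilde q)$ be any medium with any $J$ sources, and denote its waves by $\tilde u_j$. Suppose that $\Phi_0$ is an isometry of $\SO$ onto an open subset of $\tilde M$, that $\tilde q\circ\Phi_0=q$, and that
\[
\Phi_0^*\tilde u_j=u_j\quad\text{on }\RR\times\SO,\qquad j=1,\dots,J .
\]
Then $\Phi_0$ extends to an isometry $\Phi$ of $(M,g)$ onto $(\tilde M,\tilde g)$ with $\tilde q\circ\Phi=q$. Moreover, $\Phi(p_j)=\tilde p_j$, $t_j=\tilde t_j$ and $\alpha_j=\tilde\alpha_j$ for all $j$.
\end{thm}

\subsection{Examples}
On a closed manifold the hypotheses can always be met.

\begin{cor}\label{cor:closed}
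For every closed connected Riemannian manifold $(M,g)$ of dimension $n\ge2$ there is $\ep>0$ with the following property. If $\{p_1,\dots,p_J\}$ is $\ep$-dense in $M$, then the conclusion of Theorem \ref{thm:main} holds for every $q$ and every nonempty open set $\SO$.
\end{cor}

Recall that a compact manifold with strictly convex boundary is \emph{simple} if any two points are joined by a unique geodesic, depending smoothly on them.

\begin{cor}\label{cor:euclid}
Let $B\Subset B_1$ be concentric open balls in $\RR^n$, $n\geq 2$, and let $g$ be Euclidean outside $B$. There is $\ep>0$, depending only on $g$ and the balls, with the following property. Assume that either
\begin{enumerate}[\upshape(a)]
\item the points $p_j$ include an $\ep$-dense subset of $\overline{B_1}$, or
\item $(\overline{B_1},g)$ is simple and the points $p_j$ include an $\ep$-dense subset of $\pa B_1$.
\end{enumerate}
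Let $\tilde g$ be any metric on $\RR^n$ that is Euclidean outside $B$, and let $q,\tilde q$ vanish outside $B$. If $u_j=\tilde u_j$ on $\RR\times\SO$ for all $j$ and some nonempty open set $\SO\subset\RR^n\setminus\overline B$, then $g=\Phi^*\tilde g$ and $q=\tilde q\circ\Phi$ for a diffeomorphism $\Phi$ equal to the identity outside $B$.
\end{cor}

For isotropic media no gauge remains.

\begin{cor}\label{cor:acoustic}
Consider the acoustic equation
\[
(\rho c^2)^{-1}\pa_t^2u_j-\nabla\cdot(\rho^{-1}\nabla u_j)=\alpha_j\,\delta_{t_j}\otimes\delta_{p_j},\qquad u_j=0\ \text{ for } t<t_j,
\]
where $c,\rho\in C^\infty(\RR^n)$ are positive and equal to $1$ outside $B$. If \textup{(a)} or \textup{(b)} holds for $g=c^{-2}dx^2$, then the recordings on any nonempty open subset of $\RR^n\setminus\overline B$ determine $c$ and $\rho$ among all such pairs.
\end{cor}

We note the limits of these results. The recordings are used for all times, and we make no attempt to minimise $J$. The problem with a single source is not settled here, and neither is the problem with exterior sources and an arbitrary non-simple metric.

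\subsection{Relation to existing literature}
When all sources supported in $\SO$ are available, the manifold is determined by the Boundary Control method \cite{BK,HLOS}, which rests on Tataru's unique continuation theorem \cite{Tataru}. The method needs a family of waves that is dense in $L^2$ on each domain of influence. Infinitely many experiments can also be encoded in one specially designed source, as in \cite{HLO}, where the source has infinitely many point singularities.

Travel times from interior point sources determine a manifold when the sources fill an open set \cite{LS}. From finitely many such sources one obtains an approximate reconstruction \cite{dHILS}. A recent study of the recovery of a wave speed from point sources, based on propagation of singularities, is \cite{ISTU}.

For formally determined problems the main tool is the method of Bukhgeim and Klibanov \cite{BuK}. It requires nonvanishing initial data, and so does not apply to a medium at rest. For such a medium, coefficients close to constants were treated in \cite{Romanov,MPS}. Rakesh and Salo \cite{RS} obtained a global result for a potential in Euclidean space, using two opposite plane waves.

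The closest results on the leading coefficients are due to Oksanen, Rakesh and Salo. In \cite{ORS1}, finitely many directions of plane waves are shown to distinguish the flat metric from other metrics. In \cite{ORS2}, two non-flat time-independent metrics are compared, under a pseudoconvexity condition, a no-caustics condition and a spanning condition, and the data include certain complementary solutions in addition to the plane waves. The paper \cite{ORS3} treats time-dependent metrics, under geometric conditions that hold near the Minkowski metric; see also \cite{FO} for stability in a formally determined Lorentzian problem. To our knowledge, no earlier result determines a general smooth metric, or a general smooth wave speed, exactly from finitely many point sources.

Our argument shares some tools with the strategy of Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2}, in the form given to it by Gomes and Oksanen \cite{GO}. There, unique continuation across strictly pseudoconvex surfaces is combined with a wave that is focused at an interior point by duality with an observability estimate. This shows that the waves in the two media agree at that point up to a gauge, and Gaussian beams then reveal the coefficients.

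With finitely many sources there is no control with which to focus the incident waves, so we focus the dual wave instead. It is a Gaussian beam with complex frequency, concentrated near a boundary point of the known region, and a Carleman estimate plays the part of the observability estimate. The product of this beam with an incident wave is a wave packet, against which the difference of the metrics is shown to be negligible.Two features of the argument remove the need for a convex foliation and for complementary solutions. First, every covector at the boundary point reflects one of the incident rays transversally into the known region. Second, the imaginary part of the frequency is chosen according to that reflection, and this makes the weight pseudoconvex whatever the curvature of the boundary.

Several tools are borrowed. The use of solutions as coordinates follows \cite{LLS}, and is related to the wave gauge in \cite{ORS1}. The Carleman estimate is of H\"ormander's type \cite[Chapter 28]{H}, the beams go back to \cite{Ralston}, and the wave packets to \cite{CF}. That reflected waves detect singularities of the coefficients is familiar from linearised seismic imaging \cite{Beylkin}.

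\subsection{Organisation of the paper}
Section \ref{sec:prelim} contains preliminaries on arrival directions and on first order equations. In Section \ref{sec:direct} we describe the solutions to \eqref{eq:wave} and reduce the inverse problem to a local one. The Carleman estimate is proved in Section \ref{sec:carleman}. In Section \ref{sec:proof} we prove Theorem \ref{thm:main} and its corollaries, using two lemmas whose proofs are postponed. These are the Gaussian beam construction of Section \ref{sec:beams} and the wave packet estimates of Section \ref{sec:packets}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Arrival directions}
We identify $T_xM$ with Euclidean $\RR^n$. The dot product is always extended bilinearly to complex vectors.

\begin{lem}\label{lem:directions}
There is $\ep_n>0$ such that $x$ is surrounded whenever $\SE(x)$ is $\ep_n$-dense in the unit sphere. If $x$ is surrounded, then $\SE(x)$ lies in no affine hyperplane, and there is $c_0>0$ such that for all unit vectors $b,b_1,b_2$ the tensors $e\otimes e$ with
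\begin{equation}\label{eq:c0}
e\in\SE(x),\qquad e\cdot b\ge c_0,\qquad |e\cdot b_1|\ge c_0,\qquad |e\cdot b_2|\ge c_0
\end{equation}
span the space of symmetric $2$-tensors.
\end{lem}
\begin{proof}
If the first claim failed, a limit of normalised quartics would be a nonzero quartic vanishing on an open hemisphere, which is impossible.

Let $x$ be surrounded. Suppose that a quadratic form $h$ vanishes on all $e\in\SE(x)$ with $e\cdot b>0$, $e\cdot b_1\ne0$ and $e\cdot b_2\ne0$. The quartic $h(e,e)(e\cdot b_1)(e\cdot b_2)$ is then zero, so $h=0$. The existence of $c_0$ follows by compactness in $(b,b_1,b_2)$. Finally, if $e\cdot b=c$ on $\SE(x)$, then the form $(e\cdot b)^2-c^2|e|^2$ vanishes there, and this form is nonzero since $n\ge2$.
\end{proof}

\subsection{Approximate Cauchy problems}
Let $z=(z',z_n)\in\RR^n$, and let $\pi$ be a real vector parameter, one component of which is called $\theta$. We work near a point $(0,\pi_0)$. A smooth function of $(z,\pi)$ is called \emph{flat} if it vanishes to infinite order on $\{\theta=0\}\cup\{z_n=0\}$. By Taylor's formula, it is then $O(|\theta z_n|^N)$ for every $N$.

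\begin{lem}\label{lem:flat}
Let $\mathcal H(z,\pi,\xi')$ be smooth, holomorphic in $\xi'$, and real when $\theta=0$ and $\xi'$ is real. Prescribe smooth data on $z_n=0$ that are real when $\theta=0$. Then
\[
\pa_n\Theta=\mathcal H(z,\pi,\nabla'\Theta)
\]
has a smooth local solution modulo flat functions, which takes these data and is real when $\theta=0$. Likewise, a linear equation $\pa_na=X\cdot\nabla'a+c_1a+c_2$, with $X$ real when $\theta=0$, is solvable modulo flat functions for any smooth data.
\end{lem}
\begin{proof}
Suppose that $\theta=0$ at $\pi_0$. On $\theta=0$ we solve a real Hamilton--Jacobi equation. Each further Taylor coefficient in $\theta$ is found from a linear equation along one real vector field transversal to $z_n=0$. Borel's lemma gives a function $\Theta^{(1)}$ that satisfies the equation and the data to infinite order at $\theta=0$.

The equation and the data also determine a formal power series $\sum_m c_m(z',\pi)z_n^m$. The Taylor coefficients $c_m^{(1)}$ of $\Theta^{(1)}$ in $z_n$ obey the same recursion up to errors vanishing to infinite order at $\theta=0$. Hence $c_m-c^{(1)}_m$ vanishes to infinite order there. We add to $\Theta^{(1)}$ a Borel sum $\sum_m\chi(z_n/\ep_m)z_n^m(c_m-c_m^{(1)})$, where $\chi$ is a cutoff. This sum also vanishes to infinite order at $\theta=0$, and the result is the required solution.

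If $\theta\ne0$ at $\pi_0$, a Borel sum of the formal series suffices. The linear case is treated in the same way.
\end{proof}

\section{Direct problem and local reduction}\label{sec:direct}

\subsection{The wave of a point source}
We drop the index $j$. The operator $A=-\Delta_g+q$ is essentially self-adjoint and bounded below. For $\sigma=\Im\omega\ge\sigma_0$, with $\sigma_0\geq1$ large, we set
\[
\hat u(\omega)=\int e^{i\omega t}u(t)\,dt=\alpha e^{i\omega t_j}(A-\omega^2)^{-1}\delta_p .
\]
This function is locally integrable and smooth away from $p$. Since $n\ge2$, its modulus tends to infinity at $p$.

We also use the standard description of $\WF(u)$ for $t>t_j$, see \cite{DH}. It consists exactly of the characteristic covectors carried by the unit speed geodesics that leave $p$ at time $t_j$. In particular, for $x\ne p$, the arrival time $\psi(x)$ is the least $t$ for which $(t,x)$ lies in the singular support of $u$.

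\begin{lem}\label{lem:direct}
Locally uniformly in $x\neq p$, and for $\sigma\ge\sigma_0$, we have
\begin{equation}\label{eq:crude}
|\nabla^i\hat u(\omega,x)|\le C|\omega|^Ce^{-\sigma\psi(x)},\qquad i=0,1,2 .
\end{equation}
If the source is regular at $x_0$, then there are $\delta>0$ and smooth functions $\beta_i$ near $x_0$, with $\beta_0\ne0$, such that for every $N$
\begin{equation}\label{eq:hadamard}
\hat u=(-i\omega)^{\frac{n-3}2}e^{i\omega\psi}\Big(\sum_{i<N}\beta_i\,(-i\omega)^{-i}+R_N\Big),\qquad
\|R_N\|_{C^2}\le C_N\big(|\omega|^{-N}+|\omega|^{C}e^{-\delta\sigma}\big).
\end{equation}
\end{lem}
\begin{proof}
Let $v_m$ be the $2m$-fold primitive of $u$ in $t$ that vanishes for $t<t_j$. By the spectral theorem, $u$ is continuous in $t$ with values in a fixed negative order local Sobolev space, and grows at most exponentially. Away from $p$ we have $Av_m=-v_{m-1}$. By elliptic regularity, $v_m$ is therefore $C^2$ away from $p$ for large $m$, with exponentially bounded derivatives. It vanishes for $t<\psi(x)$, and $\hat u=(-i\omega)^{2m}\hat v_m$. This gives \eqref{eq:crude}.

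Let the source be regular at $x_0$. For $x$ near $x_0$ and $\delta$ small, the set of $x_1$ with $d_g(p,x_1)+d_g(x_1,x)\le d_g(p,x)+2\delta$ lies near the minimising geodesic from $p$ to $x_0$, and so avoids the cut locus of $p$. By finite speed of propagation, Hadamard's parametrix \cite[Section 17.4]{H} therefore describes $u$ for $t<\psi(x)+2\delta$. Thus
\[
v_m(t+\psi(x),x)-\sum_{i<N'}\beta_i(x)\,\chi_+^{\,i+2m-\frac{n-1}2}(t),\qquad \chi_+^a(t)=\frac{t_+^a}{\Gamma(a+1)},
\]
is as smooth as we please in $t<2\delta$ once $N'$ is large. It vanishes for $t<0$, and $\beta_0\neq0$. We split it with a cutoff equal to $1$ for $t\le\delta$ and supported in $t<2\delta$, and take Laplace transforms. The two parts give the two terms in the bound for $R_N$.
\end{proof}

\subsection{Coordinates formed from waves}

\begin{lem}\label{lem:coords}
Let $x_0$ be surrounded. There are $n+1$ sources, regular at $x_0$, with the following property for all large $s$. Writing $E_0,\dots,E_n$ for their functions $\hat u(is)$, we have $E_0(x_0)\ne0$, and $X=(E_1,\dots,E_n)/E_0$ is a chart near $x_0$. In this chart, and in any affine image of it,
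\begin{equation}\label{eq:gauge}
E_0^{-1}AE_0+s^2=-\Delta_g-2\nabla\log|E_0|\cdot\nabla=-g^{ab}\pa_a\pa_b=:\SL .
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem:directions} we can choose sources whose directions $e_0,\dots,e_n$ at $x_0$ are affinely independent. The $E_a$ are real, and \eqref{eq:hadamard} gives $\nabla\log|E_a|(x_0)=-se_a+O(1)$. So $X$ is a chart for large $s$. The first equality in \eqref{eq:gauge} follows from $(A+s^2)E_0=0$. This operator annihilates the constants and the components of $X$, so it has no lower order terms.
\end{proof}

\subsection{Reduction to a local problem}\label{sec:local}
Consider two media as in Theorem \ref{thm:main}. A \emph{matching} on an open set $\Omega\subset M$ is a local isometry $\Phi:\Omega\to\tilde M$ such that $\tilde q\circ\Phi=q$ and $\Phi^*\tilde u_j=u_j$ on $\RR\times\Omega$ for all $j$. By comparing the singularities of the Laplace transforms, we see that a matching satisfies
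\begin{equation}\label{eq:poles}
\Phi(x)=\tilde p_j\iff x=p_j .
\end{equation}

\begin{lem}\label{lem:ucp}
Let $\Omega$ be connected, and let $\Phi$ be an isometry of $\Omega$ onto an open set, with $\tilde q\circ\Phi=q$. If $\Phi$ is a matching on a nonempty open subset of $\Omega$, then it is a matching on $\Omega$.
\end{lem}
\begin{proof}
The Laplace transform of $u_j-\Phi^*\tilde u_j$ is annihilated by $A-\omega^2$ outside at most two points, whose complement in $\Omega$ is connected. By elliptic unique continuation \cite[Section 17.2]{H} it vanishes outside these points. It is locally integrable, so it is zero.
\end{proof}

Now let $\Phi$ be a matching on a geodesic ball $B(p,r_1)$, where $r_1$ is less than the injectivity radius at $p$. Let $x_0\in\pa B(p,r_1)$ be surrounded. Our main task is to extend $\Phi$ across $x_0$, and we keep this setting until Proposition \ref{prop:extend}.

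On the ball we have
\begin{equation}\label{eq:exp}
\Phi=\exp_{\Phi(p)}\circ\, d\Phi_p\circ\exp_p^{-1}.
\end{equation}
The right-hand side is smooth near $x_0$, and by continuity its differential at $x_0$ is an isometry. Let $\tilde x_0$ be its value at $x_0$. If the $j$th source is regular at $x_0$, then $\tilde x_0\ne\tilde p_j$, because the Laplace transform of $\tilde u_j$ stays bounded along the image of the ball near $\tilde x_0$.

Choose $E_a$ and $X$ as in Lemma \ref{lem:coords}, with $s$ large for both media. Form $\tilde E_a$ and $\tilde X$ from the corresponding sources in $\tilde M$. Since $\tilde X\circ\Phi=X$ on the ball near $x_0$, the map $\tilde X$ is a chart near $\tilde x_0$, and \eqref{eq:gauge} holds for it too.

We use $X$ and $\tilde X$ to identify neighbourhoods of $x_0$ and $\tilde x_0$ with one neighbourhood of a point in $\RR^n$. After an affine change of variables, this point is $0$ and $g(0)=\tilde g(0)=I$. We may also arrange that $\Phi$ is the identity on a small Euclidean ball
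\[
D=\{\varrho<0\},\qquad \varrho(x)=|x+R\nu|-R,\qquad \nu=(0,\dots,0,1).
\]
For a source that is regular at $0$, let $U$ and $\tilde U$ be the Laplace transforms of its two waves, divided by $E_0$ and $\tilde E_0$ respectively. Put $w=U-\tilde U$. By \eqref{eq:gauge},
\begin{equation}\label{eq:w}
Pw=h^{ab}\pa_a\pa_bU,\qquad P=\tilde\SL-s^2-\omega^2,\qquad h^{ab}=g^{ab}-\tilde g^{ab}.
\end{equation}
Both $w$ and $h$ vanish in $D$. We shall show that $h$ vanishes near $0$.

Nothing has been assumed about the cut loci in $\tilde M$. The next lemma provides the control that we need.

\begin{lem}\label{lem:arrival}
For a source that is regular at $0$, we have $|\tilde\psi(x)-\psi(x)|=o(\varrho(x))$ as $x\to0$ with $\varrho(x)>0$.
\end{lem}
\begin{proof}
The two waves have the same singular support over $D$, so $\tilde\psi=\psi$ in $D$. Let $e=\nabla\psi(0)$, and let $\tilde e$ be the final velocity of any minimising $\tilde g$-geodesic from $\tilde p$ to $0$. The first variation inequality gives
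\[
\tilde\psi(z)\le\tilde\psi(0)+\tilde e\cdot z+o(|z|).
\]
Taking $z\in D$, we find that $\tilde e=e-t\nu$ with $t\ge0$.

Suppose that $t>0$. As $e$ and $\tilde e$ are unit vectors, $t=2e_n$ and $\tilde e_n=-e_n<0$. The geodesic thus continues into $D$, where it carries singularities of $\tilde u=u$. Each of these is also carried by a $g$-geodesic from $p$. Letting the point tend to $0$, we obtain a minimising $g$-geodesic from $p$ to $0$ with final velocity $\tilde e\ne e$. This contradicts regularity.

Hence $\tilde e=e$. By compactness, the final velocities of minimising $\tilde g$-geodesics to $x$ tend to $e$ as $x\to0$. So the Lipschitz constant of $\tilde\psi-\psi$ on $\{|x|<r\}$ tends to zero with $r$. Since $\tilde\psi-\psi$ vanishes on $\overline D$, the claim follows.
\end{proof}

\section{Carleman estimate}\label{sec:carleman}

From now on $\ang{\xi,\eta}_x=\tilde g^{ab}(x)\xi_a\eta_b$, extended bilinearly, and $\nabla$ denotes the coordinate gradient. We shall measure $h$ with the weight $e^{-\tau\varphi}$, where
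\[
\varphi(x)=x_n+\Big(1+\frac1{2R}\Big)|x|^2-\frac L2x_n^2
\]
and $L$ is chosen below. We have $\varrho\le x_n+|x|^2/(2R)$ and $x_n=\varrho+O(|x|^2)$. So for each $L$ there is $r_0>0$ such that
\begin{equation}\label{eq:varphi}
\varphi\ge\tfrac12\varrho+\tfrac12|x|^2\qquad\text{when }\varrho\ge0,\ |x|\le r_0 .
\end{equation}

\subsection{Choice of the sources and of the weight}
Let $(k,\theta)\in\RR^n\times[0,\infty)$ satisfy $|k|^2+\theta^2=1$, and set
\[
\zeta=k+i\theta\nu,\qquad b=2k_nk-(|k|^2-\theta^2)\nu .
\]
A computation gives $\Im((\zeta\cdot\zeta)\bar\zeta)=\theta b$ and $|b|=|\zeta\cdot\zeta|$. With $c_0$ as in Lemma \ref{lem:directions}, we call $(k,\theta,e)$ \emph{admissible} if $e\in\SE(0)$ and
\begin{equation}\label{eq:admissible}
e\cdot b\ge c_0|b|,\qquad |e_n|\ge c_0,\qquad |e\cdot\zeta|\ge c_0 .
\end{equation}
The last two conditions follow from \eqref{eq:c0} with $b_1=\nu$ and $b_2$ parallel to $k$. For $\theta=0$, the first says that the reflection of $e$ in the plane $k^\perp$ points into $D$. The admissible triples form a compact set. For each $e\in\SE(0)$ we fix a source with this direction, and denote its arrival time by $\psi$.

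For an admissible triple, the equation $(\zeta-\varpi e)\cdot(\zeta-\varpi e)=\varpi^2$ has the solution
\begin{equation}\label{eq:varpi}
\varpi=\frac{\zeta\cdot\zeta}{2e\cdot\zeta}=\lambda+i\theta\varsigma,\qquad \lambda\in\RR,\quad\varsigma=\frac{e\cdot b}{2|e\cdot\zeta|^2}\ge0 .
\end{equation}
Put $\phi=\varphi-\varsigma\psi$ and $\mu=\nabla\phi(0)=\nu-\varsigma e$, and consider the characteristic set
\[
\SC=\{\eta\in\RR^n:\ |\eta|^2-\theta^2|\mu|^2=\lambda^2-\theta^2\varsigma^2,\quad \eta\cdot\mu=\lambda\varsigma\}.
\]
It contains $k-\lambda e$. This is clear for $\theta>0$, and follows by continuity for $\theta=0$. The following transversality property is what replaces convexity of the boundary.

\begin{lem}\label{lem:transversal}
If $(k,\theta,e)$ is admissible and $\eta\in\SC$, then $\eta_n^2+\theta^2\mu_n^2>0$.
\end{lem}
\begin{proof}
Suppose that $\eta_n=\theta\mu_n=0$. Then $\varsigma\ne0$. Indeed, if $\theta>0$ then $\varsigma e_n=1$, and if $\theta=0$ then $|b|=1$. Let $e'=e-e_n\nu$, so that $|e'|<1$. The equations defining $\SC$ become
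\[
\lambda=-\eta\cdot e',\qquad |\eta|^2-\lambda^2+\theta^2\varsigma^2(1-|e'|^2)=0 .
\]
These force $\eta=0$, $\lambda=0$ and $\theta=0$. But $\lambda=1/(2e\cdot k)\ne0$ when $\theta=0$.
\end{proof}

Writing $\phi''$ for the Hessian at $0$, we define
\begin{gather*}
\gamma_1=-\tfrac12\nabla_x\big(\ang{\eta,\eta}_x-\theta^2\ang{\mu,\mu}_x\big)\big|_{x=0},\qquad
\gamma_2=-\nabla_x\ang{\eta,\mu}_x\big|_{x=0},\\
\SB(\eta)=\eta\cdot\gamma_2-\mu\cdot\gamma_1-\phi''(\eta,\eta)-\theta^2\phi''(\mu,\mu).
\end{gather*}
The polynomial $\SB$ is even, and equals $L(\eta_n^2+\theta^2\mu_n^2)$ plus terms independent of $L$. By Lemma \ref{lem:transversal} and compactness, we can fix $L$ so large that
\begin{equation}\label{eq:pseudoconvex}
\SB>0\ \text{ on }\SC\quad\text{for all admissible triples.}
\end{equation}

\subsection{The estimate}\label{sec:parameters}
Fix an admissible triple $(k_0,\theta_0,e)$, and let $\pi=(k,\theta,y)$ vary near $\pi_0=(k_0,\theta_0,0)$. Here $y\in\RR^n$ will be the centre of a beam. We now set $\zeta=k+i\theta\nabla\varphi(y)$, write $\zeta_0$ for its value at $\pi_0$, and define $\varpi$ and $\xi$ by
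\begin{equation}\label{eq:xi}
\xi=\zeta-\varpi\nabla\psi(y),\qquad\ang{\xi,\xi}_y=\varpi^2 .
\end{equation}
As $e\cdot\zeta_0\ne0$, the implicit function theorem gives a smooth solution $\varpi(\pi)$ that agrees with \eqref{eq:varpi} at $y=0$. Expanding \eqref{eq:xi}, we see that
\begin{equation}\label{eq:factor}
\varpi=\beta(\pi)\ang{\zeta,\zeta}_y,\qquad \beta\text{ smooth},\qquad\beta(\pi_0)=\frac1{2e\cdot\zeta_0}.
\end{equation}
Since $\varpi$ is real when $\theta=0$, we can still write $\varpi=\lambda+i\theta\varsigma$ with $\lambda,\varsigma$ real and smooth. We still put $\phi=\varphi-\varsigma\psi$, so that $\Im\xi=\theta\nabla\phi(y)$.

The large parameters are $\tau>0$ and $\kappa\in\RR^n$. They determine
\[
\Lambda=(|\kappa|^2+\tau^2)^{1/2},\qquad(k,\theta)=(\kappa,\tau)/\Lambda,\qquad\omega=\Lambda\varpi,\qquad\sigma=\Im\omega=\tau\varsigma .
\]
No upper bound on $\Lambda/\tau$ is assumed. Norms without a subscript are $L^2$ norms.

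\begin{prop}\label{prop:carleman}
If $r$ is small, $\pi$ is close to $\pi_0$ and $\tau$ is large, then
\[
\|e^{-\tau\phi}W\|\le C\|e^{-\tau\phi}PW\|,\qquad W\in C_c^\infty(\{|x|<2r\}).
\]
\end{prop}
\begin{proof}
Write $D_a=-i\pa_a$ and $\|v\|_1^2=\|\nabla v\|^2+\Lambda^2\|v\|^2$. We have
\[
e^{-\tau\phi}Pe^{\tau\phi}=P_1-i\tau P_2+P_3,
\]
where $\|P_3v\|\le C\|v\|_1$ and $P_1,P_2$ are the symmetric operators
\begin{align*}
P_1&=D_a\tilde g^{ab}D_b-\tau^2\ang{\nabla\phi,\nabla\phi}_x-\Re\omega^2,\\
P_2&=\tilde g^{ab}(\pa_a\phi)D_b+D_b\,\tilde g^{ab}(\pa_a\phi)+2\Lambda\lambda\varsigma .
\end{align*}
Moreover,
\begin{equation}\label{eq:square}
\|(P_1-i\tau P_2)v\|^2=\|P_1v\|^2+\tau^2\|P_2v\|^2+\tau(-i[P_1,P_2]v,v).
\end{equation}
At $x=0$, $\pi=\pi_0$ and frequency $\Lambda\eta$, the principal symbols of $P_1$, $P_2$ and $-i[P_1,P_2]$ are $\Lambda^2p_1(\eta)$, $\Lambda p_2(\eta)$ and $4\Lambda^2\SB(\eta)$, where
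\[
p_1=|\eta|^2-\theta^2|\mu|^2-\lambda^2+\theta^2\varsigma^2,\qquad p_2=2(\eta\cdot\mu+\lambda\varsigma).
\]
The common zeros of $p_1$ and $p_2$ form the set $-\SC$. By \eqref{eq:pseudoconvex}, there are therefore $C_1,c>0$ with
\[
C_1\big((1+|\eta|^2)^{-1}p_1^2+p_2^2\big)+4\SB\ge c(1+|\eta|^2),\qquad\eta\in\RR^n .
\]

We apply Plancherel's theorem to the operators with frozen coefficients, and then restore the coefficients. For $v$ supported in $\{|x|<2r\}$, this changes $(|D|^2+\Lambda^2)^{-1/2}P_1v$ and $P_2v$ by at most $C\ep\|v\|_1$ in $L^2$, where $\ep=r+|\pi-\pi_0|+\Lambda^{-1}$. It changes the quadratic form of the commutator by at most $C\ep\|v\|_1^2$. For small $\ep$ we obtain
\[
\tfrac c2\|v\|_1^2\le2C_1\big(\Lambda^{-2}\|P_1v\|^2+\|P_2v\|^2\big)+(-i[P_1,P_2]v,v).
\]
If $\tau\ge2C_1$, then \eqref{eq:square} gives $\frac c2\tau\|v\|_1^2\le\|(P_1-i\tau P_2)v\|^2$. For large $\tau$ the term $P_3v$ is absorbed.
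\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $\chi_0\in C_c^\infty(\{|x|<r_0\})$ equal to $1$ near $0$, and consider the symmetric matrix-valued function
\[
f=f_\tau=\chi_0e^{-\tau\varphi}h .
\]
We need two lemmas. The first is proved in Section \ref{sec:beams} and the second in Section \ref{sec:packets}. We write $P^t$ for the transpose of $P$ with respect to $dx$.

\begin{lem}\label{lem:beam}
In the setting of Section \ref{sec:parameters}, there are $c>0$ and a smooth function $\Theta(x,\pi)$, defined near $(0,\pi_0)$, such that $\Theta=0$ and $\nabla\Theta=\xi$ at $x=y$, and
\begin{equation}\label{eq:imag}
\Im\Theta\ge\theta\big(\phi(x)-\phi(y)+c|x-y|^2\big)\qquad(\theta\geq0).
\end{equation}
For every $N$ there is a polynomial $a$ in $\Lambda^{-1}$, with coefficients smooth in $(x,\pi)$ and with $a=1$ at $x=y$, such that $v=e^{-\tau\phi(y)}e^{i\Lambda\Theta}a$ satisfies
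\begin{equation}\label{eq:beam}
|e^{\tau\phi}v|\le C,\qquad|e^{\tau\phi}P^tv|\le C\Lambda^{-N}\qquad(\tau\geq1).
\end{equation}
If $\zeta_0\cdot\zeta_0=0$, then the Hessian of $\Theta$ at $(0,\pi_0)$ can be chosen independently of $e$.
\end{lem}

\begin{lem}\label{lem:blowup}
Suppose that $0\in\spt h$. Then $\|f_\tau\|=e^{-o(\tau)}$. Moreover, there are a nonzero symmetric matrix-valued $F\in\Sch'(\RR^n)$ and a sequence of parameters $(\tau,\kappa,y,m)$ with
\[
\tau\to\infty,\qquad y\to0,\qquad\log\Lambda=o(\tau),\qquad0<m\le\Lambda^{2n}/\|f_\tau\|,
\]
which have the following property. Whenever $G_\tau\to G$ in $\Sch(\RR^n)$,
\begin{equation}\label{eq:blowup}
m\int e^{i\kappa\cdot z}\,G_\tau(\Lambda^{1/2}z)\,f_\tau(y+z)\,dz\longrightarrow\ang{F,G}.
\end{equation}
\end{lem}

\subsection{Testing against a wave packet}
With $z=x-y$, we define the total phase
\[
S=\omega(\psi(x)-\psi(y))+\Lambda\Theta-i\tau(\varphi(x)-\varphi(y)).
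\]
By \eqref{eq:xi} and \eqref{eq:imag},
\begin{equation}\label{eq:S}
S=\kappa\cdot z+\Lambda\Sigma(z,\pi),\qquad\Sigma=O(|z|^2),\qquad\Im S\ge c\tau|z|^2,
\end{equation}
where $\Sigma$ is smooth. Let $Q$ be the Hessian of $\Sigma$ in $z$ at $(0,\pi_0)$. Then $\Im Q\ge0$, and $\Im Q$ is positive definite if $\theta_0>0$. If $\zeta_0\cdot\zeta_0=0$, then $\varpi(\pi_0)=0$, and $Q$ is independent of $e$.

Let $\chi\in C_c^\infty(\{|x|<2r\})$ be equal to $1$ for $|x|\le r$. We write $\mathbf a:f=\mathbf a_{ab}f^{ab}$.

\begin{prop}\label{prop:packet}
For every small $r$ there is $\delta>0$ with the following property. For every $N$ there is a matrix-valued polynomial $\mathbf a$ in $\Lambda^{-1}$ and $\omega^{-1}$, with coefficients smooth in $(x,\pi)$, such that
\begin{equation}\label{eq:packet}
\Big|\int\chi e^{iS}\,\mathbf a:f\,dx\Big|\le C\big(|\omega|^{-N}+\Lambda^Ce^{-\delta\sigma}\big)\|f\|+C\Lambda^Ce^{-\delta\tau}
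\end{equation}
whenever $\pi$ is close to $\pi_0$, $\tau$ is large and $\sigma\ge\sigma_0$. At $(0,\pi_0)$, the constant term of $\mathbf a$ is a nonzero multiple of $e\otimes e$.
\end{prop}
\begin{proof}
By \eqref{eq:w},
\begin{equation}\label{eq:cut}
P(\chi w)=\chi h^{ab}\pa_a\pa_bU+[\tilde\SL,\chi]w .
\end{equation}
We have $\tau\phi=\tau\varphi-\sigma\psi$ and $1\le|\omega|\le C\Lambda$. So \eqref{eq:crude} gives
\[
\|e^{-\tau\phi}\chi h^{ab}\pa_a\pa_bU\|\le C\Lambda^C\|f\|.
\]
The commutator term is supported where $\varrho\ge0$ and $r\le|x|\le2r$. There we apply \eqref{eq:crude} to both media, and obtain
\[
\big|e^{-\tau\phi}[\tilde\SL,\chi]w\big|\le C\Lambda^C\exp\big(-\tau\varphi+\tau\varsigma|\psi-\tilde\psi|\big).
\]
As $\varsigma$ is bounded, Lemma \ref{lem:arrival} gives $\varsigma|\psi-\tilde\psi|\le\varrho/2$ for small $r$. By \eqref{eq:varphi}, the right-hand side is then at most $C\Lambda^Ce^{-\tau r^2/2}$. Proposition \ref{prop:carleman} now yields
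\[
\|e^{-\tau\phi}\chi w\|\le C\Lambda^C\big(\|f\|+e^{-\tau r^2/2}\big).
\]
We multiply \eqref{eq:cut} by the beam $v$ of Lemma \ref{lem:beam} and integrate by parts. Taking the order in \eqref{eq:beam} large, we get, for any prescribed $N'$,
\begin{equation}\label{eq:paired}
\Big|\int\chi v\,h^{ab}\pa_a\pa_bU\,dx\Big|\le C\Lambda^{-N'}\|f\|+C\Lambda^Ce^{-\tau r^2/2}.
\end{equation}

By \eqref{eq:hadamard}, the function $(-i\omega)^{-(n+1)/2}e^{-i\omega\psi}\pa_a\pa_bU$ is a polynomial in $\omega^{-1}$ with constant term $E_0^{-1}\beta_0\,\pa_a\psi\,\pa_b\psi$, up to an error $O(|\omega|^{-N}+\Lambda^Ce^{-\delta\sigma})$. Let $\mathbf a$ be the product of this polynomial with $a$. On the support of $\chi$,
\[
e^{i\omega\psi}v\,h=e^{i\Lambda\lambda\psi(y)}e^{iS}a f ,
\]
and $|e^{iS}|\le1$. Substituting into \eqref{eq:paired} and decreasing $\delta$ gives \eqref{eq:packet}.
\end{proof}

\subsection{Local uniqueness}

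\begin{prop}\label{prop:local}
The tensor $h$ vanishes near $0$.
\end{prop}
\begin{proof}
Suppose that $0\in\spt h$, and take the sequence and the distribution $F\ne0$ of Lemma \ref{lem:blowup}. Passing to a subsequence, we may assume that $(k,\theta)\to(k_0,\theta_0)$. We shall show that $F=0$.

We use \eqref{eq:packet} with $N=8n+4$, with the same $\tau$ and $y$, and with $\kappa$ replaced by points $\kappa^\sharp=\kappa+O(\Lambda^{1/2})$. The associated quantities are marked by $\sharp$. Note that $\pi^\sharp\to\pi_0$ and $\Lambda^\sharp/\Lambda\to1$. In both cases below, the right-hand side of \eqref{eq:packet} will be $O(\Lambda^{-2n-1}\|f\|)$, so that it tends to zero after multiplication by $m$. We write $Z=\Lambda^{1/2}z$.

\smallskip
\emph{Case 1: $\zeta_0\cdot\zeta_0\ne0$.} Let $(k_0,\theta_0,e)$ be admissible. By \eqref{eq:varpi}, $\varpi(\pi_0)\ne0$ and $\varsigma(\pi_0)>0$. Hence $|\omega^\sharp|\ge c\Lambda$ and $\sigma^\sharp\ge c\tau$. Since $\log\Lambda=o(\tau)$ and $\|f\|=e^{-o(\tau)}$, the right-hand side of \eqref{eq:packet} is as claimed.

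Let $\vartheta\in C_c^\infty(\RR^n)$. We take $\kappa^\sharp=\kappa+\Lambda^{1/2}K$ and integrate against $\vartheta(K)\,dK$. This gives
\[
m\int e^{i\kappa\cdot z}\,G_\tau(\Lambda^{1/2}z):f(y+z)\,dz\to0,
\]
where
\[
G_\tau(Z)=\chi(y+z)\int e^{i\Xi}\,\mathbf a^\sharp\,\vartheta(K)\,dK,\qquad\Xi=K\cdot Z+\Lambda^\sharp\Sigma(z,\pi^\sharp).
\]

We claim that $G_\tau$ is bounded in $\Sch$. The function $\Lambda\Sigma$ is homogeneous of degree one in $(\kappa,\tau)$ and vanishes to second order at $z=0$. So each $K$-derivative of $\Lambda^\sharp\Sigma$ of positive order is $O(\Lambda^{1/2}|z|^2)=O(r|Z|)$. If $r$ is small, then $|Z\cdot\nabla_K\Xi|\ge|Z|^2/2$. Also $\Im\Xi\geq0$, and the derivatives of $\mathbf a^\sharp$ are bounded. Each integration by parts along $Z\cdot\nabla_K$ therefore gains a factor $|Z|^{-1}$, while each $Z$-derivative costs at most a factor $1+|Z|$. This proves the claim.

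Locally uniformly, and hence in $\Sch$, the functions $G_\tau$ converge to a nonzero multiple of
\[
e^{iQ(Z,Z)/2}\,\SF\vartheta(Z)\;e\otimes e,\qquad\SF\vartheta(Z)=\int e^{iK\cdot Z}\vartheta(K)\,dK .
\]
By \eqref{eq:blowup}, the distribution $e^{iQ(Z,Z)/2}F:(e\otimes e)$ annihilates $\SF\vartheta$. It is tempered, since $\Im Q\ge0$, and the functions $\SF\vartheta$ are dense in $\Sch$. So $F:(e\otimes e)=0$. By Lemma \ref{lem:directions}, the tensors $e\otimes e$ with $(k_0,\theta_0,e)$ admissible span the symmetric tensors. Thus $F=0$.

\smallskip
\emph{Case 2: $\zeta_0\cdot\zeta_0=0$.} Now $k_0\perp\nu$ and $|k_0|=\theta_0=2^{-1/2}$, so $\Lambda$ is comparable to $\tau$. Fix $K\in\RR^n$, and let
\[
\kappa^\sharp=\kappa+\Lambda^{1/2}K+t\nu,\qquad t\in\{0,\tau^{1/4}\}.
\]
The imaginary part of $(\Lambda^\sharp)^2\ang{\zeta^\sharp,\zeta^\sharp}_y$ is $2\tau\ang{\kappa^\sharp,\nabla\varphi(y)}_y$. For one of the two values of $t$ we therefore have $|\ang{\zeta^\sharp,\zeta^\sharp}_y|\ge c\tau^{-3/4}$. We choose this value, and pass to a subsequence along which the argument of $\ang{\zeta^\sharp,\zeta^\sharp}_y$ converges to some $\theta_*$.

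The vector $b_*=\Im(e^{i\theta_*}\bar\zeta_0)$ is nonzero. Let $e$ satisfy \eqref{eq:c0} with $b=b_*/|b_*|$, $b_1=\nu$ and $b_2=k_0/|k_0|$. Then $(k_0,\theta_0,e)$ is admissible. By \eqref{eq:factor},
\[
|\omega^\sharp|\ge c\tau^{1/4},\qquad\frac{\sigma^\sharp}{|\omega^\sharp|}\to\frac{e\cdot b_*}{|e\cdot\zeta_0|}>0 .
\]
So $\sigma^\sharp\ge c\tau^{1/4}$, and the right-hand side of \eqref{eq:packet} is again as claimed.

This time we set
\[
G_\tau(Z)=\chi(y+z)\,e^{i(\kappa^\sharp-\kappa)\cdot z+i\Lambda^\sharp\Sigma(z,\pi^\sharp)}\,\mathbf a^\sharp .
\]
By \eqref{eq:S}, the exponential is bounded by $e^{-c|Z|^2}$. So $G_\tau$ converges in $\Sch$ to a nonzero multiple of $e^{iK\cdot Z+iQ(Z,Z)/2}\,e\otimes e$. It follows that
\[
\ang{F,e^{iK\cdot Z+iQ(Z,Z)/2}}:(e\otimes e)=0 .
\]
The matrix $Q$ does not depend on $e$ or $K$, and the tensors $e\otimes e$ in question span. Hence $\ang{F,e^{iK\cdot Z+iQ(Z,Z)/2}}=0$. As $K$ was arbitrary, the Fourier transform of $e^{iQ(Z,Z)/2}F$ vanishes, and again $F=0$.
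\end{proof}

\begin{prop}\label{prop:extend}
In the setting of Section \ref{sec:local}, the map \eqref{eq:exp} is a matching near $x_0$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:local}, the map $\Phi_1=\tilde X^{-1}\circ X$ is an isometry near $x_0$. It agrees with $\Phi$ inside $B(p,r_1)$. In the common chart we have $\SL=\tilde\SL$ and $\Delta_g=\Delta_{\tilde g}$, so \eqref{eq:gauge} gives $\nabla\log|E_0|=\nabla\log|\tilde E_0|$. Since $E_0=\tilde E_0$ in $D$, the two functions agree near $0$, and so do the potentials, because $q=\Delta_gE_0/E_0-s^2$. By Lemma \ref{lem:ucp}, $\Phi_1$ is a matching near $x_0$. It maps the radial geodesics leaving the ball to geodesics, so it is given by \eqref{eq:exp}.
\end{proof}

\subsection{Global continuation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B(p,r_2)\subset\SW$, with $r_2$ less than the injectivity radius at $p$. Every germ of a matching at $p$ extends to this ball by the formula \eqref{eq:exp}. Indeed, the supremum of the radii for which the formula defines a matching cannot be less than $r_2$, by (H1) and Proposition \ref{prop:extend}.

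A local isometry on a connected set is determined by its germ at one point. It follows that the space of germs of matchings over $\SW$ is a covering space of $\SW$. It is nonempty, because $\Phi_0$ is a matching.

Suppose that $\SW=M$. By \eqref{eq:poles}, any germ at $p_1$ maps $p_1$ to $\tilde p_1$. It also satisfies $\tilde X\circ\Phi=X$, where $X$ is the chart of Lemma \ref{lem:coords} at $p_1$. So $\tilde X$ is a chart near $\tilde p_1$, and the germ is unique. The covering therefore has one sheet, and defines a matching $\Phi$ on $M$ that extends $\Phi_0$.

In the other case of (H2) the covering is trivial. The sheet through a germ of $\Phi_0$ is a matching on $\SW$, and agrees with $\Phi_0$ on the connected set $\SW\cap\SO$. We again obtain a matching $\Phi$ on $M$ that extends $\Phi_0$.

Since $M$ is complete, the local isometry $\Phi$ is a covering of $\tilde M$. By \eqref{eq:poles}, the fibre over $\tilde p_1$ is $\{p_1\}$, so $\Phi$ is an isometry. Applying the wave operator to $\Phi^*\tilde u_j=u_j$ shows that the sources agree.
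\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Let $\ell$ be half the injectivity radius of $M$, and let $e\in T_xM$ be a unit vector. A source close to $\exp_x(-\ell e)$ is regular at $x$, and its direction is close to $e$. This is uniform in $(x,e)$ by compactness. So for small $\ep$ every set $\SE(x)$ is $\ep_n$-dense, and we can take $\SW=M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euclid}]
By Lemma \ref{lem:ucp} we may take $\SO=\RR^n\setminus\overline B$. Let $\SW$ be a concentric ball with $B\Subset\SW\Subset B_1$. Then (H2) holds. In case (a), hypothesis (H1) follows as in the previous proof, with $\ell$ small.

In case (b), geodesics of $\overline{B_1}$ minimise length within $\overline{B_1}$. They also do so in $\RR^n$, since the nearest point projection onto $\overline{B_1}$ does not increase length. A geodesic from $p\in\pa B_1$ to $x\in\overline\SW$ continues to minimise beyond $x$, so a source at $p$ is regular at $x$. Its direction depends continuously on $(x,p)$, and for each $x$ every direction occurs. Uniform continuity gives (H1) for small $\ep$.
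\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:acoustic}]
Let $g=c^{-2}dx^2$, $m=(c^{n-2}/\rho)^{1/2}$ and $q=\Delta_gm/m$. Then $mu_j$ solves \eqref{eq:wave}, with a different nonzero strength, and $m=1$ outside $B$. If two pairs give the same recordings, Corollary \ref{cor:euclid} provides a conformal diffeomorphism of $\RR^n$ that is the identity outside $B$. Conformal maps are real analytic, so it is the identity. Thus the two pairs have the same $c$ and the same $q$. Both functions $m$ solve $(-\Delta_g+q)m=0$ and equal $1$ outside $B$, so they coincide by unique continuation. Hence the densities agree.
\end{proof}

\section{Gaussian beam construction}\label{sec:beams}

We prove Lemma \ref{lem:beam}. The beams must be accurate uniformly as $\theta\to0$. In that limit they are concentrated only on the scale $\tau^{-1/2}$, which can be far larger than $\Lambda^{-1/2}$. This is the reason for solving the equations to infinite order on $\theta=0$ as well as at the centre.

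\subsection{The Hessian of the phase}
In this subsection all quantities are evaluated at $(0,\pi_0)$. There $\xi=\eta+i\theta\mu$ with $\eta\in\SC$, and $\xi_n\ne0$ by Lemma \ref{lem:transversal}. We claim that there are real symmetric matrices $H_1,H_2$ with
\begin{equation}\label{eq:hessian}
H_1\eta-\theta^2H_2\mu=\gamma_1,\qquad H_1\mu+H_2\eta=\gamma_2,\qquad H_2-\phi''>0 .
\end{equation}

Suppose first that $\eta$ and $\mu$ are linearly independent. Take $H_2=\phi''+tI$ with $t=\SB(\eta)/|\xi|^2$, which is positive by \eqref{eq:pseudoconvex}. Then
\[
H_2(\eta,\eta)+\theta^2H_2(\mu,\mu)=\eta\cdot\gamma_2-\mu\cdot\gamma_1 .
\]
This is exactly the condition for the prescribed vectors $H_1\eta$ and $H_1\mu$ to come from a symmetric matrix.

Otherwise $\eta=t_1l$ and $\mu=t_2l$ for a unit vector $l$. The two equations in \eqref{eq:hessian} then form a linear system for $H_1l$ and $H_2l$, with determinant $t_1^2+\theta^2t_2^2=|\xi|^2>0$. Its solution satisfies
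\[
l\cdot(H_2-\phi'')l=\SB(\eta)/|\xi|^2>0 .
\]
With $l_1=(H_2-\phi'')l$, we may take $H_2-\phi''=(l\cdot l_1)^{-1}l_1\otimes l_1+I-l\otimes l$, which is positive definite. For $H_1$ we take any symmetric matrix with the prescribed value on $l$. This proves the claim.

If $\zeta_0\cdot\zeta_0=0$, then $\lambda=\varsigma=0$, so $\eta=k_0$, $\mu=\nu$ and $\phi=\varphi$. We then use the same $H_1,H_2$ for all $e$.

\subsection{The phase and the amplitude}
Let $z=x-y$. Since $\xi_n\ne0$, the eikonal equation
\[
\ang{\nabla\Theta,\nabla\Theta}_x=\varpi^2
\]
can be solved for $\pa_n\Theta$ near $\nabla\Theta=\xi$, and takes the form considered in Lemma \ref{lem:flat}. We solve it modulo flat functions, with the data
\[
\Theta|_{z_n=0}=\xi'\cdot z'+\tfrac12(H_1+i\theta H_2)(z',z').
\]
By \eqref{eq:xi}, $\nabla\Theta=\xi$ at $x=y$. As $\Theta$ is real when $\theta=0$, we can write $\Theta=\Theta_1+i\theta\Theta_2$ with $\Theta_1,\Theta_2$ real and smooth. At $x=y$ we have $\Theta_2=0$ and $\nabla\Theta_2=\nabla\phi(y)$.

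Take the real part of the eikonal equation, and its imaginary part divided by $\theta$, and differentiate them in $x$ at $(0,\pi_0)$. This shows that the Hessians of $\Theta_1,\Theta_2$ satisfy the two equations in \eqref{eq:hessian}. They also agree with $H_1,H_2$ on $\nu^\perp\times\nu^\perp$.

Let $H_1^0,H_2^0$ be the differences. A symmetric matrix that vanishes on $\nu^\perp\times\nu^\perp$ and annihilates a vector with nonzero last component is zero. If $\theta_0>0$, we apply this to $(H_1^0+i\theta_0H_2^0)\xi=0$. If $\theta_0=0$, we apply it first to $H_1^0\eta=0$ and then to $H_2^0\eta=0$. In both cases the Hessians are $H_1$ and $H_2$. So $\Theta_2-\phi$ is uniformly convex in $x$ near $(0,\pi_0)$, and \eqref{eq:imag} follows.

For the amplitude we write
\[
e^{-i\Lambda\Theta}P^t(e^{i\Lambda\Theta}a)=\Lambda^2\big(\ang{\nabla\Theta,\nabla\Theta}_x-\varpi^2\big)a+\Lambda Ta+(\tilde\SL^t-s^2)a .
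\]
Here $T$ is $-2i\ang{\nabla\Theta,\nabla\,\cdot\,}_x$ plus a smooth function. After division by the coefficient of $\pa_n$, its vector field is real when $\theta=0$. By Lemma \ref{lem:flat} we can solve
\[
Ta_0=0,\qquad Ta_i=-(\tilde\SL^t-s^2)a_{i-1},\quad 1\le i\le N,
\]
modulo flat functions, with $a_0=1$ and $a_i=0$ for $i\ge1$ on $z_n=0$. Let $a=\sum_{i\le N}\Lambda^{-i}a_i$.

By \eqref{eq:imag}, $|e^{\tau\phi}v|\le Ce^{-c\tau|z|^2}$. For every $N'$ we also have
\[
|e^{\tau\phi}P^tv|\le C\big(\Lambda^{-N}+\Lambda^2\theta^{2N'}|z|^{2N'}\big)e^{-c\tau|z|^2}\le C\big(\Lambda^{-N}+\Lambda^2\theta^{2N'}\tau^{-N'}\big).
\]
Since $\theta^2/\tau=\theta/\Lambda\le1/\Lambda$, the choice $N'=N+2$ gives \eqref{eq:beam}. This proves Lemma \ref{lem:beam}.

\section{Wave packet estimates}\label{sec:packets}

It remains to prove Lemma \ref{lem:blowup}. By \eqref{eq:varphi} we have
\begin{equation}\label{eq:fbounds}
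|f|\le Ce^{-\tau|x|^2/2},\qquad\|\nabla f\|\le C\tau .
\end{equation}
As $\varphi(0)=0$ and $0\in\spt h$, we also have $\|f\|\ge c_\ep e^{-\ep\tau}$ for every $\ep>0$. This is the first assertion.

Fix $\tau\ge4$, and regard $\Lambda=\Lambda(\kappa)$ as a function of $\kappa$. For $G\in\Sch$ we set
\[
T_G(y,\kappa)=\Lambda^{n/4}\int e^{i\kappa\cdot z}G(\Lambda^{1/2}z)f(y+z)\,dz .
\]
Plancherel's theorem in $y$ gives
\begin{equation}\label{eq:plancherel}
\iint|T_G|^2\,dy\,d\kappa=(2\pi)^{-n}\int|\SF f(\xi)|^2\int\Lambda^{-n/2}\big|\SF G\big(\Lambda^{-1/2}(\kappa-\xi)\big)\big|^2\,d\kappa\,d\xi .
\end{equation}
Suppose that $|\SF G(K)|\le C_G(1+|K|)^{-n}$. Then the inner integral is at most $CC_G^2$, uniformly in $\xi$ and $\tau$. Indeed, where $|\kappa-\xi|\le\Lambda(\kappa)/2$, the numbers $\Lambda(\kappa)$ and $\Lambda(\xi)$ are comparable. Elsewhere the integrand is $O(C_G^2\Lambda^{-3n/2})$.

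Let $G_\iota$, $\iota\in\mathbb N^n$, be the Hermite functions, so that $G_0$ is a Gaussian. Their constants $C_{G_\iota}$ grow polynomially in $|\iota|$. For a large fixed $N$, put
\[
T_*^2=\sum_\iota(1+|\iota|)^{-N}|T_{G_\iota}|^2 .
\]
Then
\begin{equation}\label{eq:frame}
c_1\|f\|^2\le\iint|T_{G_0}|^2\,dy\,d\kappa\le\iint T_*^2\,dy\,d\kappa\le C_1\|f\|^2 ,
\end{equation}
with constants independent of $\tau$. The lower bound comes from the region $|\kappa-\xi|\le\Lambda(\xi)^{1/2}$ in \eqref{eq:plancherel}.

Fix $0<\ep<1$. We estimate the contribution of four sets to $\iint|T_{G_0}|^2$ as $\tau\to\infty$.
\begin{enumerate}[(i)]
\item \emph{The set $\Lambda>e^{\ep\tau}$.} With $K=\Lambda^{-1/2}(\kappa-\xi)$ we have $\Lambda(\kappa)\le2\Lambda(\xi)+|K|^2$. The argument above and \eqref{eq:fbounds} then give
\[
\iint\Lambda|T_{G_0}|^2\,dy\,d\kappa\le C\int\Lambda(\xi)|\SF f|^2\,d\xi\le C\tau .
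\]
The contribution is therefore $O(\tau e^{-\ep\tau})=o(\|f\|^2)$.
\item \emph{The set $|y|>\ep$.} By \eqref{eq:fbounds}, the part of $f$ in $|x|\ge\ep/2$ has norm $o(\|f\|)$, and the upper bound in \eqref{eq:frame} applies to it. The remaining part of $f$ contributes $O(\Lambda^{n/4}e^{-\Lambda|y|^2/8}\|f\|)$ to $T_{G_0}$. The total is $o(\|f\|^2)$.
\item \emph{The set where $|y|\le\ep$ and $|T_{G_0}|<\Lambda^{-n}\|f\|$.} This contributes $O(\tau^{-n}\|f\|^2)$.
\item \emph{The set where $|T_{G_0}|<c_2T_*$, with $c_2^2=c_1/(2C_1)$.} This contributes at most $\frac12c_1\|f\|^2$.
\end{enumerate}
By \eqref{eq:frame}, for large $\tau$ there is a point $(y,\kappa)$ outside all four sets. Letting $\ep\to0$, we obtain a sequence with $\tau\to\infty$, $y\to0$, $\log\Lambda=o(\tau)$ and
\[
|T_{G_0}(y,\kappa)|\ge c_2T_*(y,\kappa),\qquad T_*(y,\kappa)\ge\Lambda^{-n}\|f\| .
\]

Put $m=\Lambda^{n/4}/T_*(y,\kappa)$, so that $m\le\Lambda^{2n}/\|f\|$. The distributions
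\[
F_\tau:G\mapsto T_G(y,\kappa)/T_*(y,\kappa)
\]
are unit vectors in the Hilbert space with squared norm $\sum_\iota(1+|\iota|)^{-N}|\ang{F,G_\iota}|^2$. The Schwartz space embeds continuously in the dual of this space. A subsequence converges weakly to some $F\in\Sch'$, and then \eqref{eq:blowup} holds. Finally, $|\ang{F,G_0}|\ge c_2$, so $F\ne0$. This proves Lemma \ref{lem:blowup}.

\begin{thebibliography}{99}
\bibitem{AFO1} S. Alexakis, A. Feizmohammadi and L. Oksanen, \emph{Lorentzian Calder\'on problem under curvature bounds}, Invent. Math. 229 (2022).
\bibitem{AFO2} S. Alexakis, A. Feizmohammadi and L. Oksanen, \emph{Lorentzian Calder\'on problem near the Minkowski geometry}, arXiv:2112.01663.
\bibitem{BK} M. I. Belishev and Y. V. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992).
\bibitem{Beylkin} G. Beylkin, \emph{Imaging of discontinuities in the inverse scattering problem by inversion of a causal generalized Radon transform}, J. Math. Phys. 26 (1985).
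\bibitem{BuK} A. L. Bukhgeim and M. V. Klibanov, \emph{Global uniqueness of a class of multidimensional inverse problems}, Soviet Math. Dokl. 24 (1981).
\bibitem{CF} A. C\'ordoba and C. Fefferman, \emph{Wave packets and Fourier integral operators}, Comm. Partial Differential Equations 3 (1978).
\bibitem{dHILS} M. V. de Hoop, J. Ilmavirta, M. Lassas and T. Saksala, \emph{Stable reconstruction of simple Riemannian manifolds from unknown interior sources}, Inverse Problems 39 (2023).
\bibitem{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators II}, Acta Math. 128 (1972).
\bibitem{FO} S. Filippas and L. Oksanen, \emph{Stability for a formally determined Lorentzian inverse problem}, arXiv:2610.10413.
\bibitem{GO} S. Gomes and L. Oksanen, \emph{The Lorentzian Calder\'on problem on vector bundles}, arXiv:2512.19601.
\bibitem{HLO} T. Helin, M. Lassas and L. Oksanen, \emph{An inverse problem for the wave equation with one measurement and the pseudorandom source}, Anal. PDE 5 (2012).
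\bibitem{HLOS} T. Helin, M. Lassas, L. Oksanen and T. Saksala, \emph{Correlation based passive imaging with a white noise source}, J. Math. Pures Appl. 116 (2018).
\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III, IV}, Springer, 1985.
\bibitem{ISTU} J. Ilmavirta, T. Saksala, A. Tarikere and G. Uhlmann, \emph{Determination of wave speed from point sources}, arXiv:2609.06225.
\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. 377 (2020).
\bibitem{LS} M. Lassas and T. Saksala, \emph{Determination of a Riemannian manifold from the distance difference functions}, Asian J. Math. 23 (2019).
\bibitem{MPS} S. Ma, L. Potenciano-Machado and M. Salo, \emph{Fixed angle inverse scattering for sound speeds close to constant}, SIAM J. Math. Anal. 55 (2023).
\bibitem{ORS1} L. Oksanen, Rakesh and M. Salo, \emph{Rigidity in the Lorentzian Calder\'on problem with formally determined data}, arXiv:2409.18604.
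\bibitem{ORS2} L. Oksanen, Rakesh and M. Salo, \emph{Fixed angle inverse scattering with non-constant velocity}, preprint, 2025.
\bibitem{ORS3} L. Oksanen, Rakesh and M. Salo, \emph{Semiglobal uniqueness for the Lorentzian Calder\'on problem}, arXiv:2608.13116.
\bibitem{RS} Rakesh and M. Salo, \emph{The fixed angle scattering problem and wave equation inverse problems with two measurements}, Inverse Problems 36 (2020).
\bibitem{Ralston} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in Studies in Partial Differential Equations, MAA Stud. Math. 23, 1982.
\bibitem{Romanov} V. G. Romanov, \emph{Investigation Methods for Inverse Problems}, VSP, 2002.
\bibitem{Tataru} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995).
\end{thebibliography}
\end{document}
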